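\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
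\newcommand{\bZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\map}{\rightarrow}

\title{Plt blowups of a smooth threefold point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the purely log terminal blowups of a smooth point of a complex 3-fold, and more generally its Koll\'ar valuations. Apart from those attached to the Du Val singularities of types $D$ and $E$, they are log canonical places of the cusps $xyz+x^p+y^q+z^r=0$. They fill explicit trees of triangles indexed by solutions of equations of Markov type. We apply the result to log canonical thresholds in three variables and to semistable divisorial contractions of 4-folds.
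\end{abstract}

\section{Introduction}

A plt blowup of a point $P\in X$ is a birational morphism $Y\map X$ which extracts a single divisor $F$ over $P$, with $(Y,F)$ purely log terminal and $-F$ relatively ample. The divisor $F$ is also called a Koll\'ar component. Adjunction to $F$ turns local questions on $X$ into questions on a log Fano variety of smaller dimension. Koll\'ar components compute log canonical thresholds, and in K-stability they are the local counterpart of special degenerations \cite{Pr}, \cite{Xu}, \cite{LX}. At a smooth point of a surface the plt blowups are the weighted blowups. This is the geometric form of Varchenko's theorem that thresholds in two variables can be read from a Newton polygon in suitable coordinates. In three variables that statement is false (\cite{KSC}, 6.45).

Plt blowups also control the semistable minimal model program. Hacking \cite{H} observed that a semistable contraction of a divisor of a 3-fold to a normal point of a fibre induces a plt blowup of that fibre. He classified the contractions by listing these blowups and lifting their weights. For a smooth fibre the resulting weights are $(a,b,1)$, and by Kawakita \cite{K} these account for all divisorial contractions to a smooth 3-fold point. The first thing needed one dimension higher is the list of plt blowups of $0\in\bC^3$.

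In this paper we give that list (Theorem~\ref{main}). There is one series for each Du Val singularity of type $D$ or $E$. Every other Koll\'ar component is, in suitable coordinates, a log canonical place of a possibly degenerate cusp
$$x_1x_2x_3+x_1^{p_1}+x_2^{p_2}+x_3^{p_3}=0 .$$
For each cusp we construct a tree of triangles of such places. Its root consists of weighted blowups, and its triangles are labelled by solutions of
\begin{equation}\label{markov}
\frac{n_1^2-1}{p_1}+\frac{n_2^2-1}{p_2}+\frac{n_3^2-1}{p_3}=n_1n_2n_3-1 .
\end{equation}
The remaining Koll\'ar components are exactly the rational points of these triangles. We deduce a substitute for Varchenko's theorem in three variables (Corollary~\ref{lct}). We also determine which blowups of a smooth fibre are induced by semistable contractions of 4-folds (Theorem~\ref{fourfold}).

The problem was studied by Kudryavtsev \cite{Ku}, who gives a description of the non-toric plt blowups in terms of a curve on the exceptional divisor of a toric blowup. We do not use his results. Blowing up such a curve and contracting the first divisor produces the $D$ and $E$ series and the first generation of our triangles. As far as we know, the later generations have appeared before only in examples coming from degenerations of del Pezzo surfaces. Liu, Xu and Zhuang (\cite{LXZ}, Section~6) found the special valuations among the log canonical places of a nodal plane cubic, and Liu and Xu \cite{LiuX} passed to the cone over this example. The special degenerations of $\bP^2$ were then classified in \cite{ABB} by producing a cubic of which the valuation is a log canonical place, and Peng \cite{Pe} treated nodal anticanonical curves on del Pezzo surfaces. Recently Liu \cite{Liu} found a similar tessellation for the special valuations of the complement of the Markov cubic surface. In the limiting case $p=(3,3,3)$, equation~(\ref{markov}) is Markov's equation, which governs the degenerations of $\bP^2$ \cite{HP}.

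The proof has two parts. We first degenerate the graded ring of the valuation until it carries a two dimensional torus action. The inequality $\nu(x_1x_2x_3)\le A(\nu)$, valid for all coordinate systems, then leaves very few possible Cox rings. In the main case we obtain a toric degeneration. We show that it persists on a triangle of valuations, and that crossing a side of the triangle is a mutation. The same inequality gives a descent to the weighted blowups.

\section{The Classification}

\begin{notn}
We work over $\bC$ and follow \cite{KM} for singularities of pairs. Let $\cO=\bC[[x_1,x_2,x_3]]$, with maximal ideal $\fm$, and let $P\in X=\Spec\cO$ be the closed point. Valuations of $\cO$ are real valued and centred at $P$. We write $\gr_\nu\cO$ for the graded ring of a valuation $\nu$ and $A(\nu)$ for its log discrepancy.
\end{notn}

\begin{defn}
A valuation $\nu$ is a \emph{Koll\'ar valuation} if $\gr_\nu\cO$ is a finitely generated $\bC$-algebra of dimension $3$ and $\Spec\gr_\nu\cO$ is klt.
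\end{defn}

The Koll\'ar valuations with value group $\bZ$ are exactly the valuations $\ord_F$ of the plt blowups $F\subset Y\map P\in X$ (\cite{LX}, Section~2; \cite{XZ}, Theorem~4.1). Writing $\fa_k=\{h\mid\nu(h)\ge k\}$, we have $Y=\Proj\bigoplus_{k\ge0}\fa_k$ and $F=\Proj\gr_\nu\cO$.

\begin{defn}
Given a polynomial $f(x_1,x_2,x_3)$, identify $X$ with the germ $(x_4=f)\subset\bC^4$. Let $w\in\bR^4_{>0}$ be weights for which the initial form of $x_4-f$ is irreducible as a Laurent polynomial. For a polynomial $h$ put
$$\nu_w(h)=\max\{w(\tilde h)\mid \tilde h\in\bC[x_1^{\pm1},\dots,x_4^{\pm1}],\ \tilde h|_X=h\},$$
where $w(\tilde h)$ is the least weight of a monomial of $\tilde h$.
\end{defn}

In the cases below $\nu_w$ extends to a valuation of $\cO$. For $w\in\bZ^4$ primitive, it corresponds to the unique exceptional divisor of the weighted blowup of $X\subset\bC^4$ which meets the open torus of $\bP(w)$. That blowup may have other exceptional divisors.

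\begin{defn}\label{cones}
Let $p_1,p_2,p_3\in\{2,3,\dots,\infty\}$ satisfy $\sum 1/p_i<1$, and put
$$f_p=x_1x_2x_3+x_1^{p_1}+x_2^{p_2}+x_3^{p_3},\qquad x_i^\infty=0 .$$
A \emph{word} is a finite sequence of indices $i$ with $p_i<\infty$ in which consecutive indices differ. To each word we attach a hyperplane $L\subset\bR^4$, integers $n_1,n_2,n_3$, and linear forms $\alpha_1,\alpha_2,\alpha_3$ on $L$ with sum $w_4$. Here $\{i,j,k\}=\{1,2,3\}$.
\begin{enumerate}
\item For the empty word, $L=(w_4=w_1+w_2+w_3)$, and $n_l=1$, $\alpha_l=w_l$ for all $l$.
\item For the word $i$, $L=(p_iw_i=w_1+w_2+w_3)$, $n_i=p_i-1$, $n_j=n_k=1$, and
$$\alpha_i=w_4-w_i,\qquad \alpha_j=w_j/n_i,\qquad \alpha_k=w_k/n_i .$$
\item Appending $j$ to a word which ends in $i$ leaves $L$, $n_i$ and $n_k$ unchanged. The other data become
$$n_j'=p_jn_in_k-n_j,\quad \alpha_j'=w_4-\alpha_j,\quad \alpha_k'=\frac{n_j}{n_j'}\,\alpha_k,\quad \alpha_i'=\alpha_j-\alpha_k' .$$
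\end{enumerate}
The \emph{cone of the word} is the set of $w\in L$ such that
$$\alpha_l>0\quad\text{and}\quad \alpha_l\ge\frac{n_l^2}{p_l\,n_1n_2n_3}\,w_4\qquad\text{for } l=1,2,3 .$$
\end{defn}

The rule for $n_j'$ exchanges the two roots of (\ref{markov}), regarded as a quadratic equation in $n_j$. So all these triples satisfy (\ref{markov}). The proof will show that the $n_l$ and the $w_l$ are positive, and that each cone is the cone over a triangle, with the $l$th side removed if $p_l=\infty$.

\begin{thm}\label{main}
Up to the choice of coordinates $x_1,x_2,x_3$, the Koll\'ar valuations of a smooth 3-fold point are precisely the valuations $\nu_w$ given by the following $f$ and $w$.
\begin{enumerate}
\item $f=f_p$, and $w$ lies in the cone of a word.
\item $w=(cw_0,w_4)$ with $c>0$ and $w_4>c\,w_0(f)$, where
\begin{enumerate}
\item[$(D_m)$] $f=x_1^2+x_2^2x_3+x_3^{m-1}$, \ $w_0=(m-1,m-2,2)$, \ $m\ge4$;
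\item[$(E_6)$] $f=x_1^2+x_2^3+x_3^4$, \ $w_0=(6,4,3)$;
\item[$(E_7)$] $f=x_1^2+x_2^3+x_2x_3^3$, \ $w_0=(9,6,4)$;
\item[$(E_8)$] $f=x_1^2+x_2^3+x_3^5$, \ $w_0=(15,10,6)$.
\end{enumerate}
\end{enumerate}
The plt blowups are given by those $w$ which are primitive vectors of $\bZ^4$.

Let $V=\Spec\gr_{\nu_w}\cO$. In case (2), $V=(f=0)\times\bA^1$. In case (1), the log discrepancy of the plt blowup is $w_4$. If $w$ is interior to its cone then
$$V=\bC^3/(\bmu_{n_1}\times\bmu_{n_2}\times\bmu_{n_3}),$$
where the coordinates have weights $\alpha_1,\alpha_2,\alpha_3$ and the factors act by $\frac1{n_1}(0,1,-1)$, $\frac1{n_2}(-1,0,1)$ and $\frac1{n_3}(1,-1,0)$. If $w$ is on the boundary then $V$ is a graded deformation of this toric variety.
\end{thm}

\begin{cor}\label{lct}
Let $\fa\subset\cO$ be an $\fm$-primary ideal. Then $\lct(\fa)$ is the minimum of $A(\nu_w)/\nu_w(\fa)$ over all coordinate systems and all plt blowups of Theorem~\ref{main}. None of these blowups can be omitted.
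\end{cor}

Let $0\in T$ be the germ of a smooth curve. Following \cite{H}, we call a family $\cX/T$ with special fibre $X$ \emph{semistable terminal} if $\cX$ is terminal and $(\cX,X)$ is dlt. A \emph{semistable divisorial contraction} is a projective birational morphism $\cY\map\cX/T$ of such families, of relative Picard number $1$, with $-K_\cY$ relatively ample and with exceptional locus a prime divisor.

\begin{thm}\label{fourfold}
Let $\pi\colon\cY\map\cX/T$ be a semistable divisorial contraction of 4-folds which contracts a divisor $E$ to a smooth point $P$ of $X$. Let $Y_1$ be the strict transform of $X$ and $F=E|_{Y_1}$. Then $F\subset Y_1\map P\in X$ is one of the plt blowups of Theorem~\ref{main}, and the discrepancy of $E$ is $A(\ord_F)$. If $\gr_{\ord_F}\cO$ has generators of degrees $d_1,\dots,d_N$, then there is a local embedding $\cX\subset\bC^N\times T$ in which $\pi$ is the weighted blowup with weights $(d_1,\dots,d_N,1)$.

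Conversely, every plt blowup of Theorem~\ref{main} is induced by a semistable divisorial contraction.
\end{thm}

\begin{rem}
A valuation may occur in Theorem~\ref{main}(1) for several choices of $p$ and of the word. For example, $p=(\infty,\infty,\infty)$ already gives all weighted blowups. In Theorem~\ref{fourfold} the blowup of $X$ does not in general determine $\pi$, and we do not list the possible equations of $\cX\subset\bC^N\times T$.
\end{rem}

\section{Proof of the Classification}

We begin with three properties of the graded ring which come from the smoothness of $X$.

\begin{lem}\label{basic}
Let $\nu=\ord_F$ define a plt blowup. Put $R=\gr_\nu\cO$, $V=\Spec R$ and $A=A(\nu)$.
\begin{enumerate}
\item $R$ is Gorenstein, and its canonical module is generated in degree $A$.
\item $\Pic(V\setminus0)=0$. The group $\Cl(V)$ is finite, and any two curves on $F$ meet.
\item If the leading forms of some elements of $\fm$ generate $R$, then three of these elements are coordinates on $X$. The sum of their degrees is at most $A$.
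\end{enumerate}
\end{lem}

\begin{proof}
Let $W=\Spec\bigoplus_{k\in\bZ}\fa_ks^{-k}$, so that $V=(s=0)\subset W$. Remove the common zeros of the elements of positive degree and divide by $\bG_m$. The result is a normal Deligne--Mumford stack $\fY$, proper over $X$, with coarse space $Y$. It contains the Cartier divisor $\fF=[(V\setminus0)/\bG_m]$, which has normal bundle $\cO_\fF(-1)$ and trivial generic stabiliser, and $\fY\setminus\fF=X\setminus P$. We have $K_\fY+\fF\sim A\fF$, so $\omega_\fF=\cO_\fF(-A)$. Since $V$ is Cohen--Macaulay, this proves (1).

It follows that $H^2(\fF,\cO_\fF(k))=0$ for $k\ge0$. A line bundle on $V\setminus0$ can be linearised, so it comes from $\fF$. By the vanishing it extends to all infinitesimal neighbourhoods of $\fF$, and then to $\fY$ by Grothendieck's existence theorem \cite{Ol}. As $\cO$ is factorial, $\Pic\fY$ is generated by $\fF$. Hence the original bundle is trivial. The variety $V\setminus0$ is \'etale locally the product of a klt surface and a line, so it is $\bQ$-factorial. It is rational because $F$ is a log del Pezzo surface. Thus $\Cl(V)$ is torsion and finitely generated. Every curve on $F$ is therefore the zero set of a homogeneous element of $R$, and so is ample.

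The elements in (3) generate $\fm$, so three of them, say $x_1,x_2,x_3$, give a basis of $\fm/\fm^2$. The pair $(X,(x_1x_2x_3=0))$ is log canonical, whence $\nu(x_1x_2x_3)\le A$.
\end{proof}

To move a valuation while keeping track of its graded ring, we use a form of Gr\"obner degeneration.

\begin{defn}
Let $R=\bigoplus_{m\in S}R_m$ be a finitely generated domain of dimension $3$ with $R_0=\bC$ and $\Spec R$ klt. Here $S$ is the semigroup of weights which occur, and it generates a lattice $M$. We assume that
$$N^+=\{\eta\in\Hom(M,\bR)\mid \eta>0\text{ on }S\setminus0\}$$
is not empty. Let $\sigma\subset\overline{N^+}$ be a rational polyhedral cone of full dimension. For $m,m'\in M$ write $m'>m$ if $m'\ne m$ and $m'-m$ is nonnegative on $\sigma$. A \emph{chart} $(R,\sigma,\iota)$ consists of these data and a linear homeomorphism $\iota\colon\prod R_m\map\cO$ such that $\iota(1)=1$ and
$$\iota(a)\iota(b)=\iota\Big(ab+\sum_{\lambda>0}\mu_\lambda(a,b)\Big).$$
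Here each $\mu_\lambda$ is a bilinear map which raises weights by $\lambda$. The \emph{rank} of the chart is the rank of $M$.
\end{defn}

For $\eta\in\sigma\cap N^+$ put $\nu_\eta(\iota(\sum a_m))=\min\{\eta(m)\mid a_m\ne0\}$. Suppose that $\eta$ is in the relative interior of the face $e$ of $\sigma$. The graded ring of $\nu_\eta$ is the vector space $R$ with product $ab+\sum_{\lambda\perp e}\mu_\lambda(a,b)$. We call this ring $R_e$; in particular $R_\sigma=R$. The same maps $\mu_\lambda$ define a flat graded family over the affine toric variety
$$B_e=\Spec\bC[\lambda\in M\mid\lambda\ge0,\ \lambda\perp e],$$
with fibre $R$ over the fixed point and $R_e$ over the open orbit. By Lemma~\ref{basic}, applied to a rational interior point of $\sigma$, the ring $R$ has rational Gorenstein singularities. So does $R_e$, by \cite{El}. Thus every $\nu_\eta$ is a Koll\'ar valuation, and we say that it \emph{lies in} the chart. Moreover $(R_e,e,\iota)$ is again a chart.

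\begin{lem}\label{refine}
\begin{enumerate}
\item A Koll\'ar valuation $\nu$ lies in a chart whose ring is $\gr_\nu\cO$, graded by the value group.
\item Let $(R,\sigma,\iota)$ be a chart and $\rho$ a $\bZ$-valued valuation of $R$ which is invariant under the grading torus. Suppose that $\gr_\rho R$ is finitely generated and klt. Then there is a chart $(\gr_\rho R,\sigma',\iota')$, graded by a sublattice of $M\oplus\bZ$, such that $\sigma\subset\sigma'$ and the two charts give the same valuations on $\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R'$ be the required ring, with semigroup $S'$ and lattice $M'$. In (1) let $\xi\colon M'\map\bR$ be the inclusion, and call $\lambda\in M'$ positive if $\xi(\lambda)>0$. In (2) call $\lambda$ positive if its image in $M$ is $>0$, or if that image is $0$ and $\rho(\lambda)>0$.

Choose homogeneous generators $a_i$ of $R'$ and lift them to $X_i\in\cO$. In (2) we first lift to homogeneous elements of $R$ and then apply $\iota$. Choose a basis of $R'$ consisting of monomials in the $a_i$, and let $\iota'$ send each to the same monomial in the $X_i$. This is a linear homeomorphism which respects the given filtrations. Let $r_j$ be homogeneous generators of the relations among the $a_i$, of weights $d_j$. Then $\iota'^{-1}(r_j(X))$ has weights in $d_j+\Lambda_j$, where $\Lambda_j\subset S'-d_j$ consists of positive elements. Since $S'$ is finitely generated, $\Lambda_j\subset\Lambda_j^0+S'$ for a finite subset $\Lambda_j^0\subset\Lambda_j$.

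Let $\sigma'$ be the cone on which $S'$ and all the $\Lambda_j^0$ are nonnegative. In (1) it has $\xi$ in its interior. In (2) it contains $\sigma$, and has $\eta+\epsilon\rho$ in its interior for $\eta$ interior to $\sigma$ and $\epsilon>0$ small. Using the $r_j$ repeatedly, we can rewrite any monomial of weight $m$ in the $X_i$ as a convergent series of basis monomials. Its part of weight $m$ is the corresponding expression in $R'$, and all other weights are $>m$ with respect to $\sigma'$. So $(R',\sigma',\iota')$ is a chart.
\end{proof}

\begin{rem}\label{marking}
We may include any homogeneous element $\bar f\in R'$ of nonzero weight among the $a_i$, with any lift $f$ of the above kind. Taking the monomial basis to be stable under multiplication by $\bar f$, we get $\iota'(\bar fa)=f\iota'(a)$ for all $a$.
\end{rem}

\begin{thm}\label{torus}
Let $(R,\sigma,\iota)$ be a chart of rank at least $2$. Then $V=\Spec R$ is one of the following, with the grading torus acting diagonally.
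\begin{enumerate}
\item[(a)] $\bC^3/G$, for a finite diagonal group $G\subset\SL_3$.
\item[(b)] $(uv+y^b+z^c=0)/G$, for a finite diagonal group $G$.
\item[(c)] $(f=0)\times\bA^1$, where $f(x_1,x_2,x_3)$ is of type $D$ or $E$ and the weights of $x_1,x_2,x_3$ in $M$ are proportional.
\end{enumerate}
\end{thm}

\begin{proof}
Fix a primitive integral $\eta$ in the interior of $\sigma$. Write $|h|$ for the degree of $h$ with respect to $\eta$, and put $A=A(\nu_\eta)$. By Lemma~\ref{basic}, $\Cl(V)$ is finite. If the rank is $3$ then $V$ is toric and (a) holds. So assume that the rank is $2$.

We use the description of the Cox ring of a normal rational affine variety with a torus action of complexity one, having only constant units and constant invariants (\cite{HW}; Type~2 in \cite{ABHW}). Its spectrum $\tilde V$ is a complete intersection in an affine space. There are $r+1$ monomials in disjoint sets of variables, and the equations are $r-1$ linear relations among these monomials, any three of which satisfy a trinomial relation. We have $V=\tilde V/G$, where $G$ is dual to $\Cl(V)$ and acts diagonally and freely in codimension one. A finite cover of the torus also acts diagonally.

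We eliminate any variable which is itself one of the monomials. If no equation remains then (a) holds. Otherwise $r\ge2$, and there are $r+2$ variables. So either one variable does not occur in the equations, or one monomial contains two variables.

We record two consequences of Lemma~\ref{basic}. First, the residue form generating $\omega_{\tilde V}$ is $G$-invariant and has degree $A$. Second, $V\setminus0$ has no nontrivial connected abelian \'etale cover.

\emph{Case 1: one variable $y$ does not occur.} Then $\tilde V$ is the product of $\bA^1_y$ and a Gorenstein klt surface. That surface is a Du Val singularity, so $r=2$ and its equation is a sum of three powers. Its grading is induced by the scalars on its covering $\bC^2_{u,v}$. Hence $V=\bC^3_{u,v,y}/H$, where $H\subset\GL_2$ is finite and acts on $y$ by the inverse of the determinant, and $A=2|u|+|y|$. If $H$ is abelian then (a) holds. Suppose that it is not.

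Choose minimal generators of $R$ of the form $h(u,v)y^k$, where $h$ is a semi-invariant binary form. No such $h$ has degree $1$. Take three generators whose degrees have sum at most $A$, as in Lemma~\ref{basic}(3). If one of them involved $y$, the degrees of the three forms $h$ would have sum at most $2$. Two of the generators would then be powers of $y$, contradicting minimality. So all three lie in $Q=\bC[u,v]^H$.

An element of $H$ with a fixed point on $\bC^3\setminus0$ either lies in $\SL_2$ or is a reflection of $\bC^2$. These elements generate a normal subgroup with abelian quotient, so they generate $H$. By Lemma~\ref{group} below, $Q$ has embedding dimension at most $3$. Thus our three elements generate $Q$, and Lemma~\ref{product} shows that $R$ is a polynomial ring over $Q$. The additional generator can be taken $M$-homogeneous. The smooth locus of $V$ has nonabelian fundamental group $H$, so $Q$ is of type $D$ or $E$. This is (c).

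\emph{Case 2: the monomials are $u^lv^{l'},y_1^{b_1},\dots,y_r^{b_r}$, with $l\ge l'\ge1$ and $b_i\ge2$.} Let $d$ be their common degree. Then
\begin{equation}\label{disc}
A=|u|+|v|+\sum d/b_i-(r-1)d\le|u|+|v| .
\end{equation}
Choose monomials as minimal generators of $R$. Let $\Pi$ be the product of three of them given by Lemma~\ref{basic}(3), so that $|\Pi|\le A$. It has at least three factors, so by (\ref{disc}) it is not divisible by $uv$. None of the three generators divides another. Hence $\Pi$ involves at least two variables, and if it involves exactly two then each has exponent at least $0+1+2=3$.

If $r\ge3$, then $|u|+|v|\le d$ and (\ref{disc}) give $A\le d/b_i$ for every $i$. So $\Pi$ involves no $y_i$, which is impossible. Thus $\tilde V=(u^lv^{l'}+y^b+z^c=0)$, with $2\le b\le c$. If $l=1$ we have (b). We assume $l\ge2$ and derive a contradiction. We have
$$A=d/b+d/c-(l-1)|u|-(l'-1)|v|<|y|+|z| .$$
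So $\Pi$ involves one of $u,v$ and one of $y,z$. It cannot be divisible by $y^3$, so it is divisible by $z^3$, and $c>2b$. If $l'\ge2$ then $A\le d/b+d/c-d/2\le|z|$, so $l'=1$. The singularity $u^l+y^b+z^c=0$ transverse to the $v$-axis is Du Val. This leaves $b=2$, with either $l=2$ or $(l,c)=(3,5)$. Finally $A-|z|=d/2-(l-1)|u|\le|v|/2$, so $\Pi$ does not involve $v$. The three generators therefore lie in $Q=\bC[u,z]^G$.

The group $G$ is generated by elements with a fixed point on $\tilde V\setminus0$. If the fixed point is not on the $v$-axis, the element fixes $u$ or $z$. If it is on the $v$-axis, the eigenvalues satisfy
$$\epsilon_u^l=\epsilon_y^2=\epsilon_z^c=\epsilon_u\epsilon_y\epsilon_z ,$$
by semi-invariance of the equation and invariance of the residue form. This gives $\epsilon_u^{l-2}=\epsilon_z^2$, and in both cases $\epsilon_z^2=1$. So the group induced by $G$ on the $(u,z)$-plane has exponent at most $2$ modulo reflections. Hence $\Spec Q$ is smooth or an $A_1$ point. As $Q$ has three minimal generators, it is the $A_1$ point and they generate it. By Lemma~\ref{product}, $V=\Spec Q\times\bA^1$ is toric. Its Cox ring is then a polynomial ring, whereas $\tilde V$ is singular.
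\end{proof}

\begin{notn}
In a chart of rank $3$ we write $R=\bC[U_1,U_2,U_3]^G$ with $G\subset\SL_3$ diagonal. Let $\alpha_i\in M_\bQ$ be the weight of $U_i$. From now on $A=\alpha_1+\alpha_2+\alpha_3\in M$ denotes the weight of $\bar f=U_1U_2U_3$. The subgroup of $G$ fixing $U_i$ is cyclic, say of order $n_i$. We put $g_i=|G|/n_i$ and $\chi_i=g_i\alpha_i$. Thus $\chi_i$ is the weight of the least invariant power of $U_i$. The chart is \emph{marked} by $f=\iota(\bar f)$ if $\iota(\bar fa)=f\iota(a)$ for all $a$. In that case the $\mu_\lambda$ are $\bC[\bar f]$-bilinear.
\end{notn}

\begin{prop}\label{reduction}
A Koll\'ar valuation $\nu$ either is of type (2) in Theorem~\ref{main} or lies in a marked chart.
\end{prop}

\begin{proof}
Start with the chart of Lemma~\ref{refine}(1). Suppose that it has rank $1$. By Lemma~\ref{basic}(3) there is a homogeneous $h\in R$ of positive degree at most $A(\nu)/3$. Let $\fa=(h)+\fm_R^k$, where $\fm_R$ is the ideal of the vertex and $k\gg0$. Then $\lct(\fa)<2$, since these thresholds tend to $\lct(h)\le1$. Some Koll\'ar component $\rho$ of $V$ computes $\lct(\fa)$ (\cite{Xu}, Lemma~1; \cite{LX}, Proposition~2.10). It is toroidal over an equivariant log resolution, so it is $\bG_m$-invariant. It is not the valuation defined by the grading, for which the ratio of log discrepancy to order along $\fa$ is at least $3$. Refining by $\rho$ as in Lemma~\ref{refine}(2), we obtain a chart of rank $2$.

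So $\nu=\nu_\xi$ in a chart to which Theorem~\ref{torus} applies. In case (a) we refine, if necessary, by a monomial valuation. In case (b) we refine by $\ord_y$, which replaces the equation by $uv+z^c$. In both cases we reach rank $3$, and the chart can be marked by Remark~\ref{marking}.

In case (c), lifting the four generators of $R$ gives $\cO=\bC[[x_1,\dots,x_4]]/(f+h)$. Every monomial of $h$ has weight greater than that of $f$, and $\nu$ is induced by the weights $\xi$. Since $\cO$ is regular, $h$ has a linear term, and this can only be $x_4$. So $\xi(x_4)\ge\xi(f)$. After multiplying $x_4$ by a unit we have $h=h_0(x_1,x_2,x_3)-x_4$, with $\xi(h_0)>\xi(f)$. The Jacobian ideal of $f$ contains all monomials of weight at least that of $f$. So we can remove $h_0$ by adding terms of higher weight to $x_1,x_2,x_3$. If $\xi(x_4)>\xi(f)$ then $\nu$ is of type (2). If $\xi(x_4)=\xi(f)$ then $\nu$ is monomial in $x_1,x_2,x_3$, and lies in the evident chart marked by $x_1x_2x_3$.
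\end{proof}

We next determine how far a marked chart extends. Given an index $i$, say $i=1$, we write $n=n_1$, $g=g_1$ and
$$y=U_1,\qquad z=U_2U_3,\qquad u=U_2^n,\qquad v=U_3^n .$$
Then $R=(\bC[u,v,y,z]/(uv-z^n))^{\bar G}$ and $\bar f=yz$. The group $\bar G=G/\bmu_n$ has order $g$ and acts faithfully on each of $y$ and $z$.

\begin{defn}
A \emph{chamber} is a marked chart with the following two properties.
\begin{enumerate}
\item $\sigma=\{\chi_i\ge(n_i/p_i)A\text{ for }i=1,2,3\}$, for some $p_i\in\bZ_{>0}\cup\{\infty\}$.
\item Suppose that $p=p_i<\infty$, and let $e_i$ be the corresponding facet of $\sigma$. Put $q=\gcd(n,p)$ and $n'=pg-n$. Then $n'>0$, and for some $\beta\ne0$
\begin{equation}\label{wall}
R_{e_i}\cong\Big(\bC[u,v,y,z]\big/\big(uv-(z^{n/q}+\beta y^{n'/q})^q\big)\Big)^{\bar G}.
\end{equation}
This isomorphism sends $\bar f$ to $yz$. On the basis of monomials not divisible by $uv$, it is the identity up to terms of higher weight.
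\end{enumerate}
\end{defn}

Note that the divisor $\bar f=0$ has three components in $\Spec R$, and two in $\Spec R_{e_i}$.

\begin{prop}\label{saturate}
For every marked chart $(R,\sigma,\iota)$ there is a chamber $(R,\sigma',\iota')$, marked by the same $f$, such that $\sigma\subset\sigma'$ and $\iota^{-1}\iota'$ is the identity up to terms of higher weight. In particular the valuations on $\sigma$ are unchanged.
\end{prop}

\begin{proof}
Order the weights $\lambda>0$ by a general interior point of $\sigma$. We go through them in turn, constructing a set $\Lambda$ and arranging that $\mu_\lambda=0$ unless $\lambda$ is a sum of elements of $\Lambda$. If $\lambda$ is already such a sum, we do nothing. If not, $\lambda$ is not a sum of two weights $\lambda',\lambda''$ with $\mu_{\lambda'}$ and $\mu_{\lambda''}$ nonzero. Associativity then says that $\mu_\lambda$ is a cocycle, that is, it defines a first order deformation of the $\bC[\bar f]$-algebra $R$. If this deformation is trivial, we remove $\mu_\lambda$ by composing $\iota$ with $1+\theta$, for a $\bC[\bar f]$-linear map $\theta$ of weight $\lambda$. Otherwise we add $\lambda$ to $\Lambda$. The process converges to a map $\iota'$.

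By Lemma~\ref{T1}, every element of $\Lambda$ has the form $j\chi_i-kA$ with $j\ge1$ and $1\le k\le n_i$. Let $c_i$ be the largest ratio $k/j$ which occurs for the index $i$, or $0$ if none does. Put $\sigma'=\{\chi_i\ge c_iA\}$, so that $\sigma\subset\sigma'$. Consider the identity
$$\sum(\chi_i-c_iA)/g_i=\Big(1-\sum c_i/g_i\Big)A .$$
Evaluating it in the interior of $\sigma$ gives $\sum c_i/g_i<1$. It follows that $A\ge0$ on $\sigma'$. So $\sigma'$ is a simplicial cone in $\overline{N^+}$ on which $\Lambda$ is nonnegative, and $(R,\sigma',\iota')$ is a marked chart.

Suppose that $c_1=k/j>0$, in lowest terms. Then $\lambda=j\chi_1-kA$ is primitive and defines the facet $e=e_1$. It is the weight of $y^{k'}/z^k$, where $k'=jg-k>0$. The product on $R_e$ involves only the maps $\mu_{l\lambda}$. Since $\lambda$ spans an extremal ray of the dual cone, the first nonzero one has its weight in $\Lambda$, and so is a nontrivial cocycle.

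Compare this product with those given by the $\bar G$-equivariant equations
$$uv=z^n+\sum_{1\le l\le n/k}b_l\,y^{lk'}z^{n-lk} .$$
If the two products agree in weights below $l\lambda$, their difference in weight $l\lambda$ is a cocycle. By Lemma~\ref{T1} we can remove it by adjusting $b_l$ (if $lk\le n$) and applying a map $1+\theta$. By induction $R_e$ is given by one of these equations, and not all the $b_l$ vanish.

The right hand side is a product of a power of $z$ and $q\ge1$ semi-invariant factors $z^k+\beta y^{k'}$ with $\beta\ne0$. If it had two coprime semi-invariant factors $h_1,h_2$, then $u=h_1=0$ and $v=h_2=0$ would be disjoint curves on $\Proj R_e$. This contradicts Lemma~\ref{basic}(2). Hence it equals $(z^k+\beta y^{k'})^q$, and $n=kq$. Taking $p_1=jq$ gives (\ref{wall}).
\end{proof}

The ring (\ref{wall}) has two toric degenerations, obtained by dropping either term of the binomial. Passing from one to the other is the mutation familiar from \cite{HP} and \cite{Il}.

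\begin{prop}\label{cross}
Let $(R,\sigma,\iota)$ be a chamber with $p_1<\infty$, and put $e=e_1$. There is a chamber $(R',\sigma',\iota')$, marked by the same $f$, which has $e$ as its first facet, with the same valuations on $e$. Its ring $R'$ is the graded ring of $R_e$ for $\ord_z$. Up to constants its variables satisfy
$$z=U_1',\qquad y=U_2'U_3',\qquad u=U_2'^{\,n'},\qquad v=U_3'^{\,n'} .$$
We have $(n_1',n_2',n_3')=(n',n_2,n_3)$, $|G'|=gn'$, and $p_i'=p_i$ for all $i$.
\end{prop}

\begin{proof}
Refine the chart $(R_e,e,\iota)$ by $\ord_z$, keep the marking by Remark~\ref{marking}, and apply Proposition~\ref{saturate}. This gives a chamber with $e\subset\sigma'$ and
$$R'=\big(\bC[u,v,y,z]/(uv-\beta^qy^{n'})\big)^{\bar G}.$$
As $\bar G$ acts faithfully on $z$, we have $n_1'=n'$ and $|G'|=gn'$. Both $n_2$ and $n_2'$ equal the order of the subgroup of $\bar G$ fixing $u$. Both $\chi_2$ and $\chi_2'$ are the weight of the least $\bar G$-invariant power of $u$, so they agree on the span of $e$. The same holds for the index $3$, and $A'=A$ on this span.

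Along the relative interior of $e$ the divisor $\bar f=0$ has two components. So $e$ does not meet the interior of $\sigma'$, and lies in a facet $e'$. Its span is the plane on which $z^n$ and $y^{n'}$ have equal weight, that is, $p_1\chi_1'=n'A'$. Hence $e'$ is the first facet of $\sigma'$ and $p_1'=p_1$.

The inclusion $e\subset e'$ gives $p_2'\ge p_2$ and $p_3'\ge p_3$. Suppose that $p_2'>p_2$. Then $p_2<\infty$, and the ray $e_1\cap e_2$ lies in the relative interior of $e'$. So $\bar f=0$ has two components for the valuations on this ray, contradicting Lemma~\ref{vertex}. Thus $p_2'=p_2$, similarly $p_3'=p_3$, and $e=e'$.
\end{proof}

We say that the two chambers are \emph{adjacent along the index $1$}. Their relation to the ring (\ref{wall}) is symmetric under the exchange of $y$ and $z$.

\begin{proof}[Proof of Theorem~\ref{main}]
For $f$ and $w$ as in (2), the weights induce a filtration of $\cO$ with graded ring $\bC[x_1,\dots,x_4]/(f)$. This is a klt domain, so the filtration is the valuation $\nu_w$, and $\nu_w$ is a Koll\'ar valuation. By Propositions~\ref{reduction} and \ref{saturate}, every Koll\'ar valuation not of this type lies in a chamber. It remains to identify the chambers.

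\emph{Step 1: descent.} Consider a chamber with $G\ne1$, and a rational point $\eta$ in the interior of $\sigma$. By Lemma~\ref{basic}(3), there are three minimal monomial generators of $R$ whose product $\Pi$ has degree at most $\eta(A)$. If $\Pi$ were divisible by $U_1U_2U_3$, these generators would be $U_1,U_2,U_3$, and $G$ would be trivial. So $\Pi$ involves only two variables $U_j,U_k$, and each has exponent at least $3$. Hence $\alpha_i\ge\frac23A$ at $\eta$.

The three regions $\alpha_i\ge\frac23A$ are closed and disjoint in $N^+$. Therefore $\sigma$ lies in one of them, say the one with $i=1$, and in particular $p_1<\infty$. On $e_1$ we have $n(A-\alpha_1)=n'\alpha_1$, so $n'\le n/2$. The adjacent chamber of Proposition~\ref{cross} thus has $|G'|\le|G|/2$.

Repeating this, we find a chain of adjacent chambers $\sigma_0,\dots,\sigma_d=\sigma$ in which $\sigma_0$ has trivial group. Crossing the same index twice in succession restores $|G|$. So the indices crossed form a word.

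\emph{Step 2: the root.} For $\sigma_0$ we have $n_i=g_i=1$. So $\sigma_0=\{\alpha_i\ge A/p_i\}$ and $\sum1/p_i<1$. Its valuations are monomial in the coordinates $x_i=\iota(U_i)$, and $f$ is $x_1x_2x_3$ plus terms of higher weight. By adding terms of higher weight to the $x_i$, we remove successively all the higher terms of $f$ which involve more than one variable. This does not change the monomial valuations of $\sigma_0$.

A remaining term $x_i^l$ has $l\ge p_i$. If $p_i<\infty$ then $x_i^{p_i}$ occurs, since otherwise $\bar f=0$ would have three components along $e_i$. Thus $f=x_1x_2x_3+\sum\epsilon_ix_i^{p_i}$, with units $\epsilon_i$. As $\sum1/p_i\ne1$, we can multiply the $x_i$ by units so that $f$ becomes a unit times $f_p$.

Conversely, take any $p$ as in Definition~\ref{cones}. Define $\iota(\bar f^kU^m)=f_p^kx^m$ for the monomials $U^m$ not divisible by $\bar f$. This is a chamber with cone $\sigma_0$. Indeed, (\ref{wall}) holds for $i=1$ with $y=x_1$, $u=x_2$, $v=x_3$ and $z=x_2x_3+x_1^{p_1-1}$. By Proposition~\ref{cross}, every word is realised by a chain of chambers starting here.

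Along any such chain the $p_i$ are constant. By induction $|G|=n_1n_2n_3$, and the $n_i$ obey the rule of Definition~\ref{cones}.

\emph{Step 3: the weights.} Let $d\ge1$, and let $i$ be the last index crossed. We claim that there are monomials in the two variables other than $U_i$, with weights $m_1,m_2,m_3$, such that
$$\nu_\eta(x_l)=\eta(m_l)\quad\text{for all }\eta\in\sigma_d\cap N^+\text{ and }l=1,2,3 .$$
Consider a crossing from $\sigma_d$ to $\sigma_{d+1}$ along the index $j$, through the facet $e$. If $d=0$, the leading monomials of the three coordinates are $y,u,v$. If $d\ge1$, by induction they are monomials in $y=U_j$ and $v=U_k^{n_j}$. None of them is divisible by $z$ in $\bC[U_1,U_2,U_3]$. So adding a positive multiple of the weight of $y^{n'}/z^n$ takes $m_l$ out of $S$. The leading form of $x_l$ in the ring (\ref{wall}) is therefore this same monomial in $y,u,v$, up to a constant. It then also occurs in the expansion of $x_l$ in the new chamber, where it does not involve $U_j'=z$. Let $m_l'$ be its weight there.

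Let $\eta$ be a point of $\sigma_{d+1}$ at which all the $\alpha'$ are positive. Decrease $\alpha_j'$, keeping the other two weights fixed. The other two inequalities defining $\sigma_{d+1}$ remain true, so we arrive at a point $\eta_0\in e$. For each weight $m$ in the expansion of $x_l$ we have
$$\eta(m)\ge\eta_0(m)\ge\nu_{\eta_0}(x_l)=\eta_0(m_l')=\eta(m_l') .$$
This proves the claim.

Now put $w=(\nu_\eta(x_1),\nu_\eta(x_2),\nu_\eta(x_3),\nu_\eta(f))$. This is linear in $\eta$ on each chamber, and $w_4=\eta(A)$. After the first crossing, $w_1,w_2,w_3$ are the weights of $y,u,v$ in some order. This gives Definition~\ref{cones}(2). At a later crossing, the weights of $y$ and $v$ are the same linear functions of $w_1,w_2,w_3$ on both sides. That is, $\alpha_j=\alpha_i'+\alpha_k'$ and $n_j\alpha_k=n_j'\alpha_k'$. This gives Definition~\ref{cones}(3). So $\eta\mapsto w$ identifies $\sigma_d\cap N^+$ with the cone of the word.

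\emph{Step 4: $\nu_\eta=\nu_w$.} Passing from $\eta$ to $\eta_0$ fixes $w_1,w_2,w_3$ and does not increase $w_4$. Repeating this until we reach $\sigma_0$, we see that $x_1x_2x_3$ occurs in the initial form of $x_4-f_p$. If $x_4$ occurs too, the initial form is irreducible. If not, then some but not all of the $x_l^{p_l}$ occur. The initial form is then linear in one variable with a monomial coefficient, and is again irreducible as a Laurent polynomial.

Its quotient ring is a domain of dimension $3$, and maps to the graded ring of $\nu_\eta$ on the fraction field of $\cO$. The image has dimension $3$, because $m_1,m_2,m_3,A$ span $M_\bQ$. So the map is injective, which says that $\nu_\eta=\nu_w$.

The value group of $\nu_w$ is generated by the $w_l$, so the plt blowups correspond to primitive $w$. The Gorenstein rings $R_e$ and $R$ have the same Hilbert series, so Lemma~\ref{basic}(1) gives $A(\nu_w)=\eta(A)=w_4$. Finally, $G$ is generated by the three subgroups $\bmu_{n_i}$ by Lemma~\ref{basic}(2). It has order $n_1n_2n_3$, so it is their product.
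\end{proof}

We now prove the four lemmas used above.

\begin{lem}\label{product}
Let $\nu$ define a plt blowup, and put $R=\gr_\nu\cO$. Suppose that the leading forms of coordinates $x_1,x_2,x_3$ generate a subring $Q$ of dimension $2$ which contains every element of $R$ algebraic over it. Then $R$ is a polynomial ring in one variable over $Q$.
\end{lem}

\begin{proof}
Write $Q=\bC[x_1,x_2,x_3]/(h)$, with $h$ homogeneous of degree $d$. As an element of $\cO$, $h$ has value greater than $d$. If its leading form lies in $Q$, subtract a homogeneous polynomial with that leading form, and repeat. The process stops, since otherwise we would obtain a nonzero power series of infinite value. So there is an element $x_4=h+(\text{terms of degree}>d)$, with $\nu(x_4)>d$, whose leading form is transcendental over $Q$. The weights $\nu(x_1),\dots,\nu(x_4)$ induce a filtration of $\cO$ with graded ring $Q[x_4]$. This ring injects into $R$, so the filtration is that of $\nu$.
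\end{proof}

In the two applications the condition on $Q$ holds because $\bC(u,v)$ is algebraically closed in $\bC(u,v,y)$, and $\bC(u,z)$ is algebraically closed in $\bC(\tilde V)=\bC(u,z,y)$.

\begin{lem}\label{group}
Let $H\subset\GL_2$ be a finite nonabelian group which is generated by $\Gamma=H\cap\SL_2$ and by reflections. Then $\bC^2/H$ is smooth or Du Val.
\end{lem}

\begin{proof}
Let $H_r$ be the subgroup generated by the reflections. The group $\bar H=H/H_r$ is a quotient of $\Gamma$. It acts linearly on $\bC^2/H_r\cong\bC^2$, and freely outside the origin. We show that $\bar H\subset\SL_2$. This is clear if $H_r=1$ or $|\bar H|\le2$.

Suppose first that $H$ consists of diagonal and antidiagonal matrices, and contains an antidiagonal reflection $s$. If $\gamma\in\Gamma$ is diagonal then $\gamma^2=\gamma s\gamma^{-1}s^{-1}\in H_r$. If $\gamma\in\Gamma$ is antidiagonal then $\gamma^2=-1$, so $-s$ is a reflection in $H$ and $\gamma^2=(-s)s\in H_r$. Thus $\bar H$ has exponent at most $2$, and so has order at most $2$. If instead all reflections are diagonal, then $H_r=\bmu_n\times\bmu_n$, with invariants $u^n,v^n$. Diagonal elements of $\Gamma$ act on these with determinant $1$. Antidiagonal elements act with trace $0$ and determinant $\pm1$. The value $-1$ would give a reflection, so it does not occur.

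Otherwise the image of $H$ in $\PGL_2$ is tetrahedral, octahedral or icosahedral. Assume that $H_r\ne1$. The image of $[H,H_r]\subset\Gamma\cap H_r$ contains the normal four-group, or is the whole icosahedral group. In particular $-1\in H_r$, and $\bar H$ is a subquotient of $S_3$. Since it acts freely, its order is at most $3$.

Suppose that the order is $3$. Choose coordinates $u,v$ so that $\bar H$ is generated by $\gamma=\mathrm{diag}(\omega,\omega^2)\in\Gamma$, where $\omega$ is a primitive cube root of unity. We must show that $\gamma$ fixes the Jacobian $\prod\ell^{\,e_\ell-1}$ of $\bC^2\map\bC^2/H_r$. Here $e_\ell$ is the order of the group of reflections in the line $\ell=0$. The lines other than the axes contribute invariant factors $u^3-cv^3$. For each axis $e_\ell$ is $1$ or $3$. The two values agree, because $\mathrm{diag}(1,\omega)\gamma=\mathrm{diag}(\omega,1)$. So the axes contribute a power of $uv$, which is also invariant.
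\end{proof}

The next lemma is a relative version of a computation of Altmann \cite{Al}.

\begin{lem}\label{T1}
Let $R=\bC[U_1,U_2,U_3]^G$ be as above. Let $T^1_\lambda$ be the space of first order deformations of weight $\lambda$ of the $\bC[\bar f]$-algebra $R$. Suppose that $\lambda$ is positive at some point of $N^+$. Then $T^1_\lambda=0$ unless $\lambda=j\chi_i-kA$ with $j\ge1$ and $1\le k\le n_i$, and in that case $\dim T^1_\lambda\le1$. If moreover $i=1$ and $jg>k$, then $T^1_\lambda$ is spanned by $uv=z^n+\epsilon\,y^{jg-k}z^{n-k}$.
\end{lem}

\begin{proof}
A vector field on $V=\Spec R$ which kills $\bar f$ is tangent to the toric boundary. So the sheaf of such fields is free of rank $2$. It has no $H^1$ on $V\setminus0$, because $V$ is Cohen--Macaulay of dimension $3$. A deformation which is trivial on the three open sets $V_i=(U_i\ne0)$ is therefore trivial on $V\setminus0$, and hence on $V$.

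There are monomials $a$, $b$ and $c=U_i^{g_i}$ such that
$$V_i=\Spec\bC[a,b,c^{\pm1},\bar f]/(ab-\bar f^{\,n_i}) .$$
The deformations of $V_i$ over $\bC[\bar f]$ have as a basis the perturbations of the equation by $c^j\bar f^{\,n_i-k}$, for $j\in\bZ$ and $1\le k\le n_i$. These have weights $j\chi_i-kA$. Positivity forces $j\ge1$, and the weights with $j\ge1$ are distinct for distinct $(i,j,k)$. The last deformation in the statement restricts to one of the basis elements on $V_1$.
\end{proof}

\begin{lem}\label{vertex}
In a chamber with $p_1,p_2<\infty$, let $e=e_1\cap e_2$. Then the divisor $\bar f=0$ in $\Spec R_e$ is irreducible.
\end{lem}

\begin{proof}
Consider the flat family of cones $\cD=(\bar f=0)$ over the normal toric surface $B_e$. Its special fibre is reduced, with components $D_i=(U_i=0)$. Every component of $\cD$ dominates $B_e$ and contains the section of vertices, so it contains some $D_i$. At a general point of $D_i$ the family is smooth, so $D_i$ lies on only one component of $\cD$.

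Over one boundary curve of $B_e$ the general fibre is the divisor $yz=0$ in (\ref{wall}) for $i=1$. Its irreducible component $z=0$ specialises to $D_2\cup D_3$. So $D_2$ and $D_3$ lie on the same component of $\cD$. The other boundary curve gives the same conclusion for $D_1$ and $D_3$. Thus $\cD$ is irreducible. Over the open orbit of $B_e$ it is a product, and its fibre is the divisor in question.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lct}]
The threshold is computed by a plt blowup (\cite{LX}, Proposition~2.10). Conversely, let $F\subset Y\map X$ be a plt blowup. For $k$ sufficiently divisible we have $\fa_k\cO_Y=\cO_Y(-kF)$. Since $(Y,F)$ is plt, $F$ is the only divisor which computes $\lct(\fa_k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fourfold}]
The first part follows Hacking's argument for 3-folds \cite{H}. Let $t$ be a parameter on $T$, and put $\nu=\ord_E$. The divisor of $t$ on $\cY$ is $Y_1+E$. We have $K_\cY=\pi^*K_\cX+aE$ with $a\ge1$, so $-E$ is $\pi$-ample. Then $F$ is ample on $E$, and so connected. As $(\cY,Y_1+E)$ is dlt, $F$ is irreducible and $(Y_1,F)$ is plt. Thus $Y_1\map X$ is a plt blowup, and adjunction gives $a=A(\ord_F)$.

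For $k\ge0$ the sequence
$$0\map\cO_\cY(-kE-Y_1)\map\cO_\cY(-kE)\map\cO_{Y_1}(-kF)\map0$$
is exact, because $\cY$ is smooth in codimension $2$ and the first two sheaves are Cohen--Macaulay (\cite{KM}, Corollary~5.25). The divisor $-kE-Y_1-K_\cY$ is linearly equivalent to $-(k-1+a)E$, which is $\pi$-nef. By Kawamata--Viehweg vanishing the sequence remains exact after applying $\pi_*$. Hence $\gr_\nu\cO_{\cX,P}/(t)=\gr_{\ord_F}\cO$. So $\gr_\nu\cO_{\cX,P}$ is generated by $t$ and by lifts of the given generators, of the same degrees. These elements define the required embedding.

For the converse, take a plt blowup of a smooth algebraic 3-fold $X$, and let $W$ be as in Lemma~\ref{basic}. On $\cX=X\times T$ define
$$\nu\Big(\sum h_lt^l\Big)=\min\{\ord_F(h_l)+l\} .$$
The extended Rees algebra of $\nu$ has spectrum $W\times\bA^1_\tau$, with $t=s\tau$. So the extraction $\cY$ of $\nu$ is the quotient of an open subset of $W\times\bA^1$ by $\bG_m$, acting with finite stabilisers. The pair $(W,V)$ is plt by inversion of adjunction. The action is free at the generic points of $(s=0)$, $(\tau=0)$ and their intersection. Therefore $(\cY,Y_1+E)$ is dlt, with log canonical centres $Y_1$, $E$ and $F$.

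The divisor $Y_1+E$ is Cartier, and $\cY$ is smooth away from it and at the generic point of $F$. It follows that $\cY$ is terminal. Finally $K_\cY=\pi^*K_\cX+A(\ord_F)E$, the divisor $-E$ is $\pi$-ample, and $\rho(\cY/\cX)=1$ because $\cX$ is smooth.
\end{proof}

\section{Examples}

We write out the first few cones.

\begin{ex}
Take $p=(n+1,\infty,\infty)$ and the word $1$. The cone is given by $w_2+w_3=nw_1$ and $w_4\ge(n+1)w_1$. Here $f_p=x_1z$, where $z=x_2x_3+x_1^n$. The plt blowup is the weighted blowup of
$$X=(z=x_2x_3+x_1^n)\subset\bC^4$$
with weights $(w_1,w_2,w_3,w_4-w_1)$. In the interior of the cone, $V$ is the product of an $A_{n-1}$ point and a line. So the words of length one give the type $A$ counterpart of Theorem~\ref{main}(2).
\end{ex}

\begin{ex}
Take $p=(3,3,\infty)$, so that $f_p$ is a nodal cubic. This is the example of \cite{LXZ} and \cite{LiuX}. The word $12$ has $n=(2,5,1)$, and its cone is
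$$2w_1=w_2+w_3,\qquad 3w_2\le w_4\le\tfrac34(5w_2-w_3).$$
The point $w=(3,5,1,16)$ is interior, with $V=\bC^3/\bmu_{10}$ and $\alpha=\frac1{10}(24,135,1)$.

The alternating word of length $d$ gives, up to order, the triple $(\phi_{2d+1},\phi_{2d-1},1)$, where $\phi_l$ is the $l$th Fibonacci number. One toric divisor of $V$ is then the cyclic quotient singularity $\frac1{\phi_{2d+1}}(1,-\phi_{2d-1})$. The continued fraction $\phi_{2d+1}/\phi_{2d-1}=[3,\dots,3,2]$ has length $d$, so this divisor has embedding dimension $d+2$. Thus the number $N$ of generators in Theorem~\ref{fourfold} is unbounded. For 3-folds with a smooth special fibre, two generators always suffice.
\end{ex}

\begin{ex}
Take the cusp $p=(3,3,4)$ and the word $123$. Then $n=(2,5,39)$ and
$$\alpha_1=\frac{5w_2-w_3}{390},\qquad\alpha_2=\frac{8w_3-w_2}{78},\qquad\alpha_3=w_4-\frac{w_3}{10}.$$
The cone is
$$2w_1=w_2+w_3,\qquad 4w_3\le w_4\le\min\Big\{\tfrac34(5w_2-w_3),\ \tfrac35(8w_3-w_2)\Big\}.$$
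In its interior $V=\bC^3/\bmu_{390}$, which has transverse $A_1$, $A_4$ and $A_{38}$ singularities along the three axes. The two upper bounds for $w_4$ are attained together at $w=(33,37,29,117)$. This vector defines a plt blowup with log discrepancy $117$. By Theorem~\ref{fourfold} it is induced by a semistable contraction of discrepancy $117$ to a smooth point of a 4-fold.
\end{ex}

\end{document}
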